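\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Fnr}{\widehat{F_v^{\mathrm{nr}}}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
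\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Iso}{\underline{Iso}}

\begin{document}
\title[The Batyrev--Manin exponent for wild classifying stacks]{A quantitative Northcott property and the Batyrev--Manin exponent for wild classifying stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Darda and Yasuda defined heights on wild DM stacks, proved the Northcott property for them, and conjectured how the number of points of bounded height grows. First, we make their finiteness theorem quantitative: a rational point of height $H$ is determined by its twisted arcs up to $O(H^{\epsilon})$ choices. Next, for the classifying stack of an arbitrary finite group over an arbitrary global function field, we show that the growth exponent is the abscissa of convergence of a local series. Thus the conjectured exponent is correct exactly when a local convergence condition holds. We obtain Malle's upper bound for all tame groups, the bound $B^{1+\epsilon}$ for separable extensions of any fixed degree, and the $\ell$-torsion conjecture for function fields, with no assumption on the size of the constant field.
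\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a global field with constant field $k=\FF_q$ of characteristic $p$. In \cite{DY25}, Darda and Yasuda attach a height $H_{\cL,c}=H_{\cL}H_c$ to a line bundle $\cL$ on a possibly wild DM stack $\cX$ over $k$ and a \emph{raising function} $c$ on the space of twisted arcs of $\cX$. An $F$-point $x$ gives a twisted arc $x_v$ at each place $v$, and $H_c(x)=\prod_v q_v^{c(x_v)}$. The source of a twisted arc $\gamma$ corresponds to a local Galois extension, whose discriminant exponent we denote by $\bd(\gamma)$. The function $c$ is \emph{strongly positive} if it is real-valued and $c\ge\epsilon_0\bd$ for some $\epsilon_0>0$. For such $c$ and for ample $\cL$, they prove that there are only finitely many points of height at most $B$ \cite[Theorem 5.2]{DY25}. They also conjecture that, for suitable $c$ and outside a thin subset, the number of these points has order $B^{a}(\log B)^{b-1}$, where $a$ and $b$ are geometric invariants \cite[Conjecture 1.1]{DY25}.

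The subject of this paper is the passage from finiteness to the exponent $a$. The basic case is the classifying stack $\B G$ of a nontrivial finite group. Its twisted arcs form the moduli space $\Delta_G$ of $G$-torsors over the punctured formal disk, which is a countable union of varieties. We denote the trivial torsor by $o$. The complement of $o$ is divided into constructible sets $A_i$, called twisted sectoroids, on which $c$ is constant. By \cite[Section 8.1]{DY25}, the conjectured exponent is
\[
a(c)=\sup_i\frac{\dim A_i+1}{c(A_i)}.
\]
Let $N_c(B)$ be the number of $G$-torsors $x$ over $F$ with $H_c(x)\le B$, and let $a_F(c)$ be the abscissa of convergence of the series
\begin{equation}\label{eq:local}
\sum_{v}\ \sum_{\xi\in\Delta_G(k_v)\setminus\{o\}}q_v^{-sc(\xi)},
\end{equation}
which involves only torsors over local fields. Our main result is the following.

\begin{thm}\label{thm:main}
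For every nontrivial finite group $G$ and every strongly positive raising function $c$ on $\B G$, we have
\[
a(c)\le\liminf_{B\to\infty}\frac{\log N_c(B)}{\log B}\le\limsup_{B\to\infty}\frac{\log N_c(B)}{\log B}=a_F(c).
\]
In particular, $N_c(B)=B^{a(c)+o(1)}$ if and only if \eqref{eq:local} converges for all $s>a(c)$.
\end{thm}

The contribution of each single $A_i$ to \eqref{eq:local} converges for $s>a(c)$ by the Lang--Weil estimate. So the condition only asks for some uniformity in $i$. The class of admissible raising functions is left unspecified in \cite{DY25}, and the theorem says what it must be for $N_c(B)$ to have the predicted exponent. The condition can be checked in the following cases.

\begin{cor}\label{cor:main}
Let $F$ be any global function field.
\begin{enumerate}
\item If $p\nmid\#G$, then $N_c(B)=B^{a(c)+o(1)}$ for every $c$ which is positive away from $o$. In particular, the upper bound in the weak Malle conjecture holds over $F$.
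\item For every $n\ge2$, including $n\ge p$, the number of \'etale $F$-algebras of degree $n$ and discriminant at most $B$ is $B^{1+o(1)}$.
\end{enumerate}
\end{cor}

The upper bound in Theorem \ref{thm:main} comes from a quantitative form of the Northcott property. It holds for all the quasi-nice stacks of \cite{DY25}, in any dimension.

\begin{thm}\label{thm:northcott}
Let $\cX$ be a quasi-nice stack, let $c$ be a strongly positive raising function and let $\epsilon>0$. For $x\in\cX\langle F\rangle$, we have
\[
\#\{x'\in\cX\langle F\rangle\mid x'_v\cong x_v\text{ for every place }v\}\ll H_c(x)^{\epsilon},
\]
where the implied constant depends only on $\cX$, $c$, $F$ and $\epsilon$.
\end{thm}

This is in turn deduced from a bound on unramified covers. Its last assertion is the function field case of the $\ell$-torsion conjecture, for which see \cite{PTW21}.

\begin{thm}\label{thm:unramified}
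Let $n,m,\ell$ be positive integers and let $\epsilon>0$. Let $K/k(t)$ be a separable extension of degree $n$ whose discriminant divisor has degree $N$. Then the number of everywhere unramified \'etale $K$-algebras of degree $m$ is $O_{q,n,m,\epsilon}(q^{\epsilon N})$. In particular, $\#\Pic(K)[\ell]\ll_{q,n,\ell,\epsilon}q^{\epsilon N}$.
\end{thm}

Let us compare these statements with earlier work.
\begin{enumerate}
\item The closest result is due to Darda and Yasuda \cite{DY25b}. It gives $B^{a}\ll N_c(B)\ll B^{a+\epsilon}$ for abelian $p$-groups under a condition on $c$, and the conjectured order under a stronger one. For abelian groups, see also \cite{Lag15,He26}.
\item Gundlach and Seguin \cite{GS25,GS26} prove an exact local--global principle for two-step nilpotent $p$-groups over $k(t)$, counted by the last ramification jump. They also show that its analogue for discriminants fails.
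\item For tame $G$ and $F=k(t)$, Malle's upper bound was proved by Ellenberg--Tran--Westerland \cite{ETW} when $q$ is large in terms of $G$. In that range there are much finer results; see \cite{LL25} and the introduction of \cite{He26}.
\item Asymptotic formulas for extensions of degree $n\le5$ of global fields are given in \cite{BSW}.
\end{enumerate}
We know of no earlier result giving the conjectured exponent for arbitrary $G$ over a fixed field $F$, even in the tame case. That bounds for unramified extensions lead to Malle's upper bound is a known principle, used for solvable groups by Alberts \cite{Alb20}.

The proof of Theorem \ref{thm:unramified} occupies Sections \ref{sec:det} and \ref{sec:covers}. It is a variant of the determinant method of Bombieri--Pila \cite{BP89} and Heath-Brown \cite{HB02}, applied to the structure constants of a cover and all their Hasse derivatives. Since unramified covers have no infinitesimal automorphisms, the derivatives add almost nothing to the poles of the determinant. On the other hand, they multiply the effect of a congruence by a logarithmic factor. A logarithmic gain from weighted derivatives appears in Demailly's work on jet differentials \cite{Dem11}, and our use of Taylor expansions is modeled on an interpolation argument in list decoding \cite{BCPZZ}. The random choice of congruences is adapted from correlation rounding \cite{RT12}. Theorem \ref{thm:northcott} is proved in Section \ref{sec:northcott}, and Theorem \ref{thm:main} in Sections \ref{sec:global} and \ref{sec:BG}.

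We close the introduction with what is not proved here. We do not determine the power of $\log B$. We do not remove a thin subset, and our lower bound counts disconnected torsors as well. We also do not know whether $a_F(c)=a(c)$ holds for the discriminant of every wild group. Finally, the lower bound cannot be extended as it stands to stacks of positive dimension. In Section \ref{sec:example}, we give a raising function on $\PP^1$ with only two values for which there are fewer points than conjectured.

\subsection*{Notation}
We follow \cite{DY25} for notions concerning stacks. In particular, $\cX\langle F\rangle$ is the set of isomorphism classes of $F$-points, and $x_v$ is identified with the point over $\Fnr$ induced by $x$. For a place $v$, we write $\cO_v$, $k_v$ and $q_v=q^{\deg v}$ for the completed valuation ring, the residue field and its order. The degree of a finite set of places is the sum of their degrees. The absolute Galois groups of $F$ and $F_v$ are $\Gamma_F$ and $\Gamma_v$. We write $\Disc$ for the norm of the discriminant divisor. We put $K_0:=k(t)$ and regard $F$ as a finite separable extension of $K_0$. For $f\in K_0$, the degree of its pole divisor is $\deg f$.

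\section{A determinant method with derivatives}\label{sec:det}

\subsection{Statement}

The Hasse derivatives $D_j$ on $K_0$ are defined by $f(t+z)=\sum_{j\ge0}D_j(f)z^j$. They preserve the valuation ring of every place, including $\infty$, and satisfy $\deg D_jf\le(j+1)\deg f$.

Fix positive integers $r,\lambda$ and constants $C_1,C_2,\dots$. Let $N$ be a positive integer, let $T\ni\infty$ be a set of at most $rN$ places of $K_0$, and let $\cO\subset K_0$ be the ring of functions regular outside $T$. Let $S$ be a finite set with a family of functions $Y_\nu\colon S\to\cO$. Each $Y_\nu$ is given a \emph{weight} $w_\nu\in\ZZ_{>0}$, and there are at most $r$ of them of each weight. We denote by $M_W$ and $V_W$ the $\cO$-module and the $K_0$-vector space of functions on $S$ spanned by the monomials in the $Y_\nu$ of weight at most $W$. The operators $D_j$ act on functions pointwise.

\begin{defn}\label{def:rigid}
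We call these data a \emph{rigid system of size $N$} if the following conditions hold.
\begin{enumerate}
\item The functions of weight one separate the points of $S$, and $\deg Y_\nu(s)\le C_{w_\nu}N$ for all $\nu$ and $s$.
\item We have $D_jY_\nu\in M_{w_\nu+\lambda j}$ for all $\nu$ and $j$.
\item For each $\nu$ and each place $v$, there is a function $Y_{\nu,v}\in Y_\nu+V_{w_\nu-1}$ whose values have poles of order at most $m_{\nu,v}\ge0$ at $v$, where
\[
\sum_v m_{\nu,v}\deg v\le\begin{cases}rN&(w_\nu=1)\\ C_{w_\nu}\sqrt N&(w_\nu>1).\end{cases}
\]
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:rigid}
Let $0<\epsilon<1$. If $N$ is large in terms of $q,r,\lambda,(C_w)$ and $\epsilon$, then every rigid system of size $N$ has $\#S\le q^{\epsilon N}$.
\end{prop}

We first choose parameters, none of which depends on $N$. Put $\eta:=\epsilon/4r$ and $R:=3r^2/\eta$. For $0<\beta<1$, let $J:=\lceil 3R/(1-\beta)\rceil$. Since $\beta^{-\lambda J}\to e^{3R\lambda}$ as $\beta\to1$, we can fix $\beta$ such that
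\begin{equation}\label{eq:beta}
2(1-\beta)\beta^{-\lambda J}\le\tfrac12 .
\end{equation}
Let $\bar h(W)$ be the number of monomials of weight at most $W$ in a set of variables with $r$ members of each weight. The series $\sum_W\bar h(W)\beta^W=(1-\beta)^{-1}\prod_{w\ge1}(1-\beta^w)^{-r}$ converges. We fix $W_0$ with
\begin{equation}\label{eq:tail}
\sum_{W\ge W_0}\bar h(W)\beta^W\le1-\beta,
\end{equation}
and put $W_1:=W_0+\lambda J$. In the rest of this section, we assume that $N$ is large and that $\#S>q^{\epsilon N}$. Implied constants may depend on all the parameters except $N$.

\subsection{Choosing a congruence class}

\begin{lem}\label{lem:class}
There exist a nonempty subset $S'\subset S$ and a set $\Pi$ of places outside $T$ with $\deg\Pi\ge\eta N/3$ which have the following property. Put $h(W):=\dim V_W|_{S'}$, with $h(W)=0$ for $W<0$. Then, for $\pi\in\Pi$ and $0\le W\le W_1$, the image of $M_W$ in $k_\pi^{S'}$ has dimension at most
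\[
h'(W):=h(W)-h(W-1).
\]
\end{lem}

\begin{proof}
Put $e:=\lfloor\sqrt N\rfloor$ and $L:=\lfloor\eta\sqrt N\rfloor$. There are more than $N^3$ places of degree $e$ outside $T$. Choose such places $\pi_1,\dots,\pi_{2L}$ and a point $s\in S$, uniformly and independently at random. For $I\subset\{1,\dots,2L\}$, let $S_I$ be the set of $s'\in S$ such that $Y_\nu(s')\equiv Y_\nu(s)\pmod{\pi_i}$ for all $i\in I$ and all $\nu$ of weight one. Put $h_I(W):=\dim V_W|_{S_I}$ and $[l]:=\{1,\dots,l\}$.

The expectation of $h_{[l]}(W_1)$ is non-increasing in $l$ and lies between $0$ and $\bar h(W_1)$. Hence we can fix $l$ with $L<l\le2L$ such that it drops by at most $\bar h(W_1)/L$ from $l-1$ to $l$. For each nonempty $S''\subset S$, we also fix in advance a subset $\Omega(S'')\subset S''$ with at most $\bar h(W_1)$ elements such that restriction to $\Omega(S'')$ is injective on $V_{W_1}|_{S''}$.

Let $i\in[l]$ and $I:=[l]\setminus\{i\}$. We consider three events.
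\begin{enumerate}
\item[(a)] \emph{We have $h_I(W_1)=h_{[l]}(W_1)$.} By symmetry, this fails with probability at most $\bar h(W_1)/L$. When it holds, restriction from $S_I$ to $S_{[l]}$ is injective on $V_{W_1}|_{S_I}$, so $h_I(W)=h_{[l]}(W)$ for all $W\le W_1$.
\item[(b)] \emph{We have $s\notin\Omega(S_I)$.} For given places, the possible sets $S_I$ partition $S$ into at most $q^{rle}\le q^{\epsilon N/2}$ classes. So this fails with probability at most $\bar h(W_1)q^{-\epsilon N/2}$.
\end{enumerate}
Suppose that (b) holds. Since the functions of weight one separate points, there are $g_\nu\in k[t]$ of bounded degree such that
\[
f:=\sum_{w_\nu=1}g_\nu\,(Y_\nu-Y_\nu(s))
\]
has no zero on $\Omega(S_I)$. For each $W\le W_1$, choose $h_I(W-1)$ monomials $\mathbf m_\alpha$ of weight at most $W-1$ and as many points $s_\gamma\in\Omega(S_I)$ with $\det\bigl((f\mathbf m_\alpha)(s_\gamma)\bigr)\ne0$. Let $\Theta\in\cO$ be the product of these determinants. Then $\deg\Theta=O(N)$. All these choices can be made in terms of $s$ and $(\pi_j)_{j\in I}$ alone.
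\begin{enumerate}
\item[(c)] \emph{Event \textup{(b)} holds and $\Theta$ is a unit at $\pi_i$.} Given (b), this fails with probability $O(N^{-2})$, because $\pi_i$ is independent of $\Theta$.
\end{enumerate}

Call $i$ good if (a) and (c) hold. Each $i$ is good with probability $1-o(1)$, and the $\pi_i$ are distinct with probability $1-o(1)$. So there is an outcome in which the $\pi_i$ are distinct and at least $l/2$ indices are good. Let $S':=S_{[l]}$ and let $\Pi$ consist of the $\pi_i$ with $i$ good. Then $\deg\Pi\ge Le/2\ge\eta N/3$.

Let $\pi=\pi_i\in\Pi$. The module $M_W|_{S_I}$ is finitely generated and torsion-free of rank $h_I(W)=h(W)$. Hence $M_W|_{S_I}\otimes k_\pi$ has dimension $h(W)$, and it surjects onto the image of $M_W$ in $k_\pi^{S'}$. The $h(W-1)$ elements $f\mathbf m_\alpha$ are linearly independent in it by (c). They map to zero, since $f\equiv0\pmod\pi$ on $S'$. The lemma follows.
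\end{proof}

\subsection{Zeros and poles of a determinant}

\begin{lem}\label{lem:ineq}
For $0\le W\le W_0$, we have
\[
\sum_{j=0}^{J-1}\bigl(h(W)-h'(W+\lambda j)\bigr)\le R\sum_{i\ge0}h(W-i).
\]
\end{lem}

\begin{proof}
Order the monomials by weight and then lexicographically. Call a monomial \emph{standard} if, as a function on $S'$, it is not a $K_0$-linear combination of smaller ones. A divisor of a standard monomial is standard, and the standard monomials of weight at most $W$ form a basis of $V_W|_{S'}$. Put $n:=h(W)$. Choose $n$ points of $S'$ such that the matrix of values of this basis, with rows indexed by monomials, has determinant $\mathcal D\ne0$.

We first bound the poles of $\mathcal D$. Fix a place $v$. Replacing each $Y_\nu$ with $Y_{\nu,v}$ changes a monomial of weight $w$ by an element of $V_{w-1}$. This is a unitriangular operation on the rows, so it does not change $\mathcal D$. Thus $\ord_v\mathcal D\ge-\sum_\nu E_\nu m_{\nu,v}$, where $E_\nu$ is the sum of the exponents of $Y_\nu$ in the basis. If $w_\nu=1$, then at most $h(W-i)$ members of the basis are divisible by $Y_\nu^i$, and so $E_\nu\le\sum_{i\ge1}h(W-i)$. The sum of the other $E_\nu$ is $O(1)$. Therefore,
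\begin{equation}\label{eq:poles}
\deg\mathcal D\le r^2N\sum_{i\ge1}h(W-i)+O(\sqrt N).
\end{equation}

Next, let $\pi\in\Pi$. Write $\cO_\pi=k_\pi[[\varpi]]$ with $\varpi=t-t_0$ and $t_0\in k_\pi$. The coefficient of $\varpi^j$ in $g\in\cO$ is the residue class of $D_jg$. By the Leibniz rule and condition (2), we have $D_jM_W\subset M_{W+\lambda j}$. Hence the coefficient of $\varpi^j$ in every row lies in the image $U_j\subset k_\pi^n$ of $M_{W+\lambda j}$. These spaces increase with $j$, and $\dim U_j\le h'(W+\lambda j)$ for $j<J$. Choose coordinates on $k_\pi^n$ adapted to the flag $U_0\subset\dots\subset U_{J-1}$. In these coordinates, $n-\dim U_j$ columns are divisible by $\varpi^{j+1}$. It follows that
\[
\ord_\pi\mathcal D\ge\sum_{j=0}^{J-1}\bigl(h(W)-h'(W+\lambda j)\bigr).
\]
We may assume that the right side is positive. Its product with $\eta N/3$ is then at most $\deg\mathcal D$. The lemma follows from \eqref{eq:poles}, as the error term is absorbed by the term $Rh(W)\ge1$.
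\end{proof}

\subsection{Completing the proof of Proposition \ref{prop:rigid}}

Put $P:=\sum_{W=0}^{W_0}h(W)\beta^W\ge1$. By \eqref{eq:tail},
\[
\sum_{W=0}^{W_1}h'(W)\beta^W=(1-\beta)P+h(W_0)\beta^{W_0+1}+\sum_{W=W_0+1}^{W_1}h'(W)\beta^W\le2(1-\beta)P.
\]
Multiply the inequality of Lemma \ref{lem:ineq} by $\beta^W$ and sum over $0\le W\le W_0$. We get
\[
J\bigl(1-2(1-\beta)\beta^{-\lambda J}\bigr)P\le\frac{RP}{1-\beta}\le\frac{JP}{3}.
\]
By \eqref{eq:beta}, the left side is at least $JP/2$. This contradiction proves the proposition.

\section{Unramified covers}\label{sec:covers}

In this section, we prove Theorem \ref{thm:unramified} by arranging the unramified $K$-algebras into a small number of rigid systems. Implied constants depend only on $q,n,m$, unless indicated otherwise. There are only finitely many separable extensions of $K_0$ of bounded degree and discriminant, so we may assume that $N$ is large.

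Let $\cR$ be the set of places of $K_0$ ramified in $K$. Since $\deg\cR\le N$, we have $\#\cR=o(N)$. Fix finite places $v_0,v_1\notin\cR$ of degrees $e$ and $e+1$ with $e=O(\log N)$, and put $\Sigma:=\{v_0,v_1\}$. We take $T:=\cR\cup\Sigma\cup\{\infty\}$ and define $\cO$ as before.

\subsection{A basis with small derivatives}

The Hasse derivatives extend uniquely to any \'etale $K_0$-algebra $E$, in such a way that $f\mapsto\sum_jD_j(f)z^j$ is a ring homomorphism. They preserve the integers at every place unramified in $E$. For a basis $u=(u_1,\dots,u_d)$ of $E$, we define matrices $A_i$ over $K_0$ by $D_iu=uA_i$, and put $A(z):=\sum_{i\ge0}A_iz^i$.

\begin{lem}\label{lem:basis}
Let $E$ be an everywhere unramified \'etale $K$-algebra of degree at most $m$. There is a $K_0$-basis $u$ of $E$ with the following properties.
\begin{enumerate}
\item It is an integral basis at every place outside $\Sigma$.
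\item At $v\in\Sigma$, the matrix expressing $u$ in an integral basis and its inverse have poles of order $O(N/e)$.
\item At $v\in\Sigma$, the entries of $A_i$ have poles of order at most $i+O(e)$.
\end{enumerate}
\end{lem}

\begin{proof}
The integers of $E$ form a vector bundle $\cE$ on $\PP^1$, say of rank $d$. It has degree $-O(N)$ and $H^0(\cE(-1))=0$. So it is a sum of line bundles of degrees $O(N)$. For $v\in\Sigma$, write $\cO_v=k_v[[\varpi]]$ with $\varpi=t-t_0$. The completed stalk of $\cE$ at $v$ is a product of power series rings in $\varpi$. Hence it has an $\cO_v$-basis $b=(b_1,\dots,b_d)$ killed by all $D_i$ with $i>0$. For $\bn\in\ZZ^d$, let $\cE(\bn)$ be the bundle obtained by replacing the completed stalk at $v_0$ with $\bigoplus_j\cO_{v_0}\varpi^{n_j}b_j$.

Suppose that $\cE(\bn)=\cE'\oplus\cE''$, where the degree of each line bundle summand of $\cE'$ exceeds that of each summand of $\cE''$ by more than $e$. Choose a set $I$ of indices such that the fiber of $\cE'$ at $v_0$ projects isomorphically onto the coordinates in $I$, and increase $n_j$ by one for $j\in I$. The new bundle is an extension of $\cE''$ by $\cE'(-v_0)$, and it splits for degree reasons. Thus the difference between the largest and the smallest degree drops by $e$.

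Starting from $\bn=0$, we reach in $O(N/e)$ steps a bundle whose consecutive degrees differ by at most $e$. After a twist by a multiple of $v_0$, its degrees $m_j$ satisfy $|m_j|\le de$, and still $n_j=O(N/e)$. As $v_1-v_0$ has degree one, we can write
\[
\cE(\bn)=\bigoplus_j\cO_{\PP^1}\bigl(m_j(v_1-v_0)\bigr)u_j .
\]
This gives (1). At $v\in\Sigma$, we have $u=b\diag(\varpi^{n_j})g$, where $g$ and $g^{-1}$ have poles of order at most $de$, and where the $n_j$ are replaced with $0$ for $v=v_1$. This gives (2). It also gives $A(z)=g^{-1}\diag\bigl((1+z/\varpi)^{n_j}\bigr)\sum_iD_i(g)z^i$, which shows (3).
\end{proof}

\subsection{The functions and their weights}

Fix such a basis of $K$ itself, and let $A^K(z)$ be the associated series. Its coefficients have entries in $\cO$. Put $d:=nm$. For each unramified $K$-algebra $E$ of degree $m$, choose a basis $u$ as in Lemma \ref{lem:basis}. Let $\mu$ be the multiplication tensor of $E$ and let $\iota$ be the matrix of $K\to E$ in these bases. The tuple $x:=(\mu,\iota)$ determines the $K$-algebra $E$. Its entries are regular outside $\Sigma$ and have poles of order $O(N/e)$ at $\Sigma$.

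Applying $\sum_jz^jD_j$ to the relations which define $\mu$, $\iota$ and $A_i$, we obtain
\begin{equation}\label{eq:taylor}
\begin{gathered}
\mu(t+z)=A(z)^{-1}\circ\mu\circ(A(z)\otimes A(z)),\qquad
\iota(t+z)=A(z)^{-1}\iota A^K(z),\\
\sum_iA_i(t+z)z'^{\,i}=A(z)^{-1}A(z+z').
\end{gathered}
\end{equation}
For a $d\times d$ matrix $\phi$, put
\[
\partial\phi:=\bigl(\mu\circ(\phi\otimes1+1\otimes\phi)-\phi\circ\mu,\ -\phi\iota\bigr).
\]
The entries of the linear map $\partial$ are linear forms in $x$ with integer coefficients. Let $\Delta$ be the discriminant of the basis $u$.

\begin{lem}\label{lem:inverse}
\begin{enumerate}
\item For $v\in\cR$, some $d^2\times d^2$ minor $\delta_v$ of $\partial$ is a unit at $v$.
\item There is a linear map $\theta$ with $\theta\partial=\Delta\cdot\mathrm{id}$. It involves only the first component of $\partial\phi$, and its entries are universal integral polynomials in $\mu$ of degree less than $2d$.
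\end{enumerate}
\end{lem}

\begin{proof}
(1) An element of the kernel of $\partial$ modulo $v$ is a derivation of the integers of $E$ modulo $v$ which kills the integers of $K$. It is zero, because $E/K$ is unramified.

(2) Let $u_j^\vee$ be the dual basis for the trace form. Then $\sum_ju_ju_j^\vee=1$ and $\sum_jfu_j\otimes u_j^\vee=\sum_ju_j\otimes fu_j^\vee$ for $f\in E$. The first component of $\partial\phi$ is $\psi(f,g)=\phi(f)g+f\phi(g)-\phi(fg)$, so $\sum_j\psi(f,u_j)u_j^\vee=\phi(f)$. We multiply this formula by $\Delta$ and express $\Delta u_j^\vee$ by Cramer's rule.
\end{proof}

The divisor of $\Delta$ outside $\Sigma$ is $m$ times the discriminant divisor of $K$. So there are $O(N^2)$ possibilities for $\Delta$. There are $O(1)^{\#\cR}=q^{o(N)}$ possibilities for the positions of the minors $\delta_v$. It therefore suffices to bound a set $S$ of algebras which share $\Delta$ and these positions. We regard $x$, $A_i$ and $\delta_v$ as functions on $S$.

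We need one more function. Since $H^1(\PP^1,\cO_{\PP^1})=0$, we can choose for each member of $S$ an element $y_0\in K_0$ which is regular outside $\cR$ and has the same principal part as $1/(\Delta\delta_v)$ at each $v\in\cR$. Put
\[
y_i:=D_iy_0,\qquad \alpha:=\Delta y_0,\qquad \beta_v:=y_0\delta_v-1/\Delta .
\]
Then $\alpha$ is regular outside $\Sigma$ and has poles of order $O(N/e)$ at $\Sigma$. The function $\beta_v$ is regular at $v$, and
\begin{equation}\label{eq:bezout}
\alpha\delta_v-\beta_v\Delta=1 .
\end{equation}

Let $\kappa:=d^2+2d+3$. As the functions $Y_\nu$, we take
\begin{enumerate}
\item the entries of $x$, and $\alpha$, with weight $1$,
\item the entries of $A_i$ for $i\ge1$, with weight $(4i-2)\kappa$,
\item the functions $y_i$ for $i\ge1$, with weight $(4i-1)\kappa$.
\end{enumerate}
They take values in $\cO$. Note that $y_0\in M_1$, because $\Delta$ is a fixed unit of $\cO$.

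\begin{lem}\label{lem:system}
These functions form a rigid system of size $N$ with $\lambda=4\kappa$, and with $r$ and $(C_w)$ depending only on $q,n,m$.
\end{lem}

\begin{proof}
The first two formulas of \eqref{eq:taylor} give, for $i\ge1$,
\begin{equation}\label{eq:Dx}
D_ix=\partial A_i+\rho_i .
\end{equation}
Here each entry of $\rho_i$ is an $\cO$-linear combination of products of one entry of $x$ with entries of $A_{i_1},\dots,A_{i_l}$, where either $i_1+\dots+i_l<i$, or $i_1+\dots+i_l=i$ and $l\ge2$. Thus the entries of $\rho_i$ lie in $M_{1+(4i-4)\kappa}$, and those of $D_ix$ lie in $M_{1+(4i-2)\kappa}$. We now check the three conditions of Definition \ref{def:rigid}.

(1) The tuple $x$ separates the points of $S$. The entries of $x$ and the functions $\alpha$ and $y_0$ have degree $O(N)$, so $\deg y_i=O_i(N)$. Applying $\theta$ to \eqref{eq:Dx} expresses $\Delta A_i$ as an integral polynomial in $\mu$, $D_i\mu$ and $A_1,\dots,A_{i-1}$. By induction, the entries of $A_i$ have degree $O_i(N)$.

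(2) We have just checked this for $x$. By the last formula of \eqref{eq:taylor}, $D_jA_i$ is an integral combination of products $A_{i_1}\cdots A_{i_l}$ with $i_1+\dots+i_l=i+j$. These have weight at most $(4(i+j)-2)\kappa$. Finally, we have $D_jy_i=\binom{i+j}{j}y_{i+j}$ and $D_j\alpha=\sum_{l=0}^jD_l(\Delta)y_{j-l}$.

(3) For the functions of weight one, we take $Y_{\nu,v}=Y_\nu$. Their poles have total degree $O(N)$. We do the same for the other functions at $v\notin\cR$. There $y_i$ has no pole, and $A_i$ has poles only at $\Sigma$, of total degree $O(e(i+e))=O_i(\sqrt N)$. It remains to remove the poles of $A_i$ and $y_i$ at $v\in\cR$.

Cramer's rule gives a linear map $\theta'_v$ with $\theta'_v\partial=\delta_v\cdot\mathrm{id}$, whose entries are integral polynomials in $x$ of degree less than $d^2$. Put $\theta_v:=\alpha\theta'_v-\beta_v\theta$. Its entries belong to $V_{d^2+2d}$ and are regular at $v$. By \eqref{eq:bezout}, we have $\theta_v\partial=\mathrm{id}$. Since $D_ix$ is regular at $v$, so is
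\[
\theta_v(D_ix)=A_i+\theta_v\rho_i .
\]
The entries of $\theta_v\rho_i$ have weight at most $d^2+2d+1+(4i-4)\kappa<(4i-2)\kappa$. This is the required modification of $A_i$.

Similarly, $\alpha D_i\beta_v-\beta_vD_i\alpha$ is regular at $v$. By \eqref{eq:bezout} and the Leibniz rule, it equals
\[
y_i+\sum_{j=1}^{i}y_{i-j}\bigl(\alpha D_j\delta_v-\beta_vD_j\Delta\bigr)-\alpha D_i(1/\Delta).
\]
We have $\beta_v\in V_{d^2+1}$ and $D_j\delta_v\in V_{d^2+(4j-2)\kappa}$. Hence every term after the first has weight at most $d^2+2+(4i-2)\kappa<(4i-1)\kappa$. This is the required modification of $y_i$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:unramified}}

By Lemma \ref{lem:system} and Proposition \ref{prop:rigid}, each of the $q^{o(N)}$ sets $S$ has at most $q^{\epsilon N/2}$ elements when $N$ is large. This proves the first assertion. By class field theory, $K$ has $\ell\cdot\#\Pic(K)[\ell]$ unramified $\ZZ/\ell\ZZ$-torsors. An \'etale algebra carries only boundedly many torsor structures, so the second assertion follows.

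\section{The quantitative Northcott property}\label{sec:northcott}

Let $\cX$ and $c$ be as in Theorem \ref{thm:northcott}. The diagonal of $\cX$ is finite and unramified. So, for $x,x'\in\cX(F)$, the scheme $\Iso(x,x')$ is finite and \'etale over $F$, of bounded degree.

\begin{lem}\label{lem:iso}
The splitting field $K$ of $\Iso(x,x')$ satisfies $\Disc(K/F)\le(H_c(x)H_c(x'))^{C}$, with $C$ independent of $x$ and $x'$.
\end{lem}

\begin{proof}
Let $L$ be the compositum of the two Galois extensions of $\Fnr$ attached to the twisted arcs $x_v$ and $x'_v$. Their Galois groups embed in stabilizers of $\cX$. Hence $L$ has bounded degree, and its discriminant exponent is $O(\bd(x_v)+\bd(x'_v))$. Both points extend to $\Spec\cO_L$, and the scheme of isomorphisms between the extensions is finite and unramified over $\cO_L$. As $\cO_L$ is strictly henselian, this scheme is a disjoint union of closed subschemes of $\Spec\cO_L$. So $\Iso(x,x')$ splits over $L$, and $K$ embeds in $L$. By strong positivity, the exponent of $v$ in the discriminant of $K/F$ is $O(c(x_v)+c(x'_v))$.
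\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:northcott}]
Let $\cH:=\Iso(x,x)$ and let $K$ be its splitting field. The degree $[K:K_0]$ is bounded, and $\Disc(K/K_0)\ll H_c(x)^{2C}$ by Lemma \ref{lem:iso}. A point $x'$ as in the theorem is determined by the $\cH$-torsor $\Iso(x,x')$, which has a point over every $\Fnr$. Over $K$, it becomes an everywhere unramified torsor under a constant group. By Theorem \ref{thm:unramified}, there are $O(H_c(x)^\epsilon)$ such torsors over $K$. By Galois descent, each of them comes from at most $(\deg\cH)^{[K:F]}$ torsors over $F$.
\end{proof}

\section{From local torsors to global torsors}\label{sec:global}

\subsection{Statement}

By the \emph{exponent} of a homomorphism from $\Gamma_u$ to a finite group, we mean the discriminant exponent, over $F_u^{\mathrm{nr}}$, of the extension which it cuts out. The lower bounds in Theorem \ref{thm:main} rest on the following approximation result.

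\begin{prop}\label{prop:global}
Let $G$ be a finite group. There is a constant $d_0$ with the following property. For every $\epsilon>0$, every place $v$ and every $\rho_v\colon\Gamma_v\to G$, there is a homomorphism $\rho\colon\Gamma_F\to G$ such that
\begin{enumerate}
\item $\rho|_{\Gamma_v}$ is conjugate to $\rho_v$,
\item the set of the other ramified places of $\rho$ has degree at most $\epsilon\deg v+O_\epsilon(1)$,
\item $\rho$ has exponent at most $d_0$ at these places.
\end{enumerate}
\end{prop}

In this section, ``bounded'' means bounded in terms of $F$ and $G$, and we put $e:=\deg v+2$. We use two standard facts.

The first is the effective Chebotarev theorem \cite[Proposition 6.4.8]{FJ08}. Let $L/F$ be a Galois extension of bounded degree and genus $O(e)$. Then each element of $\Gal(L/F)$ is a Frobenius element for $\gg q^{e'}/e'$ places of degree $e'$, provided that $e'$ exceeds a constant multiple of $\log e$ and lies in the appropriate class modulo the degree of the constant field extension.

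The second is Poitou--Tate duality, which holds without restriction on the order \cite{Ces15}. Let $V$ be a finite $\Gamma_F$-module and let $V^*$ be its Cartier dual, for which we use flat cohomology. The images of $H^1(F,V)$ and $H^1(F,V^*)$ in the restricted products of the local groups are exact annihilators of each other. We use this in the following form.
\begin{enumerate}
\item[(PT)] Let $L_u\subset H^1(F_u,V)$ be subgroups, equal to the unramified classes for almost all $u$. Let $\eta_u\in H^1(F_u,V)$ be classes, almost all zero. Suppose that $\sum_u\langle\eta_u,f_u\rangle=0$ for every $f\in H^1(F,V^*)$ with $f_u\in L_u^\perp$ for all $u$. Then there is $\eta\in H^1(F,V)$ with $\eta|_{\Gamma_u}\in\eta_u+L_u$ for all $u$.
\end{enumerate}
If $V$ is unramified at $u$, the annihilator of the unramified classes is $H^1(\cO_u,V^*)$.

\subsection{Lifting through an abelian subgroup}

Let $\widetilde G$ be a group of bounded order with an abelian normal subgroup $V$. Suppose that we are given $\bar\rho\colon\Gamma_F\to\widetilde G/V$ and a lift $\rho_v\colon\Gamma_v\to\widetilde G$ of $\bar\rho|_{\Gamma_v}$. Let $S$ be the set of places other than $v$ at which $\bar\rho$ ramifies, and assume that $\bar\rho$ has bounded exponent there. We call a lift $\rho\colon\Gamma_F\to\widetilde G$ of $\bar\rho$ \emph{admissible} if $\rho|_{\Gamma_v}$ is conjugate to $\rho_v$ and $\rho$ has bounded exponent at all other places. Any two lifts, local or global, differ by a cocycle with values in $V$.

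\begin{lem}\label{lem:tame}
Suppose that $p\nmid\#V$, that $\widetilde G\to\widetilde G/V$ splits, that $\bar\rho$ is unramified at $v$, and that $\deg S\ll(\log e)^{O(1)}$. Then there is an admissible lift whose ramified places other than $v$ have total degree $\ll(\log e)^{O(1)}$.
\end{lem}

\begin{proof}
The splitting gives a lift $\tilde\rho$ which is unramified outside $S$. Write $\rho_v=\eta_v\tilde\rho$. The splitting field $K$ of $V^*$ is unramified at $v$ and has genus $O(\deg S+1)$. Let $\Sel\subset H^1(F,V^*)$ be the group of classes unramified outside $S\cup\{v\}$. Restricting to $K$ and using class field theory, we see that $\log\#\Sel=O(\deg S+1)$.

Let $f\in\Sel$ with $f_v\ne0$, and let $L/K$ be the extension cut out by $f$. If $L\ne K$, let $g$ be a nontrivial element of $\Gal(L/K)$. If $L=K$, let $g$ be a Frobenius element at $v$. In both cases, the restriction of $f$ to $\langle g\rangle$ is nonzero. By the Chebotarev theorem, $f_u\ne0$ for some place $u\ne v$ of degree $O(\log e)$.

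We add such places to $S$ one at a time, always taking $f$ among the classes which vanish at the places added so far. Each step at least halves the number of these classes. After at most $\log_2\#\Sel$ steps, we get a set $S'$ such that every $f\in\Sel$ vanishing on $S'$ vanishes at $v$. Apply (PT) with $\eta_u=0$ for $u\ne v$, taking $L_v=0$, $L_u=H^1(F_u,V)$ for $u\in S'$, and the unramified classes elsewhere. The resulting lift $\eta\tilde\rho$ is unramified outside $S'\cup\{v\}$. Its exponents are bounded, because $p\nmid\#V$.
\end{proof}

\begin{lem}\label{lem:locallift}
Suppose that $pV=0$. Then, for $u\in S$, the restriction $\bar\rho|_{\Gamma_u}$ has a lift of bounded exponent.
\end{lem}

\begin{proof}
Let $L/F_u$ be the extension cut out by $\bar\rho$, and let $\omega$ be a normalized $2$-cocycle of $\Gal(L/F_u)$ which describes the lifting problem. There is an element of $L$ of trace one with a pole of bounded order. Averaging with it writes any cocycle of positive degree with values in $V\otimes L$ as a coboundary, and increases pole orders by a bounded amount. Let $\wp$ be the Artin--Schreier operator on the second factor. We thus find a $1$-cochain $b$ with coboundary $\omega$, and then $g\in V\otimes L$ with $\wp b(\sigma)=\sigma g-g$, both with poles of bounded order. Choose $y\in V\otimes F_u^{\mathrm{sep}}$ with $\wp y=g$. The cochain $\sigma\mapsto b(\sigma)-(\sigma y-y)$ on $\Gamma_u$ has values in $V$ and coboundary $\omega$, so it defines a lift. This lift is trivial over $L(y)$, which is a compositum of Artin--Schreier extensions of $L$ of bounded conductor.
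\end{proof}

\begin{lem}\label{lem:wild}
Suppose that $pV=0$, that the splitting field $K$ of $V$ has genus $O(e)$, and that $\deg S=O(e)$. Then there is an admissible lift which is unramified outside $S\cup\{v,w\}$, for one place $w$ with
\[
\deg w\ll\log\#\Pic(K)[p]+\#S+\log e .
\]
\end{lem}

\begin{proof}
As $\Gamma_F$ has $p$-cohomological dimension at most one, there is a lift $\tilde\rho$. For each place $u$, we choose a local lift $\eta_u\tilde\rho$ as follows: it is $\rho_v$ at $v$, it is given by Lemma \ref{lem:locallift} for $u\in S$, and it is unramified otherwise. We can take $\eta_u=0$ for almost all $u$.

Let $\Sel\subset K^\times/K^{\times p}$ consist of the classes whose order is divisible by $p$ at all places not above $S\cup\{v\}$. Then $\#\Sel\le p^{O(\#S+1)}\#\Pic(K)[p]$. For $1\ne f\in\Sel$, the form $df/f$ is nonzero and has at most simple poles, all above $S\cup\{v\}$. So it has $O(e)$ zeros. By the Chebotarev theorem, there is a place $w\notin S\cup\{v\}$ of the stated degree which splits completely in $K$ and lies below no zero of any of these forms.

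Let $L_u=0$ for $u\in S\cup\{v\}$. Let $L_w$ consist of the homomorphisms $F_w^\times\to V$ which are trivial on $1+\fm_w^2$, and let $L_u$ be the unramified classes for the other $u$. Since $V^*(K)=0$, the group $H^1(F,V^*)$ injects into $H^1(K,V^*)=\Hom(V,K^\times/K^{\times p})$. A class lying in all the $L_u^\perp$ gives a homomorphism with values in $\Sel$. Above $w$, each of these values $f$ is a $p$-th power times an element of $1+\fm_w^2$, so $df/f$ vanishes there. Hence the class is zero. Thus (PT) applies, and $\eta\tilde\rho$ is the desired lift.
\end{proof}

\subsection{Completing the proof of Proposition \ref{prop:global}}

Write the image of the inertia group under $\rho_v$ as $P\rtimes C$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$. All complements of $P$ are conjugate, so we can choose a Frobenius element $\varphi\in\Gamma_v$ whose image normalizes $C$. Let $\Phi$ be a cyclic group of order $\#G$, whose generator acts by conjugation with $\rho_v(\varphi)$. Then $\rho_v$ factors as
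\[
\Gamma_v\to P\rtimes(C\rtimes\Phi)\to G,
\]
and the induced map $\Gamma_v\to\Phi$ is unramified. It suffices to construct a homomorphism from $\Gamma_F$ to the middle group. We do this in a bounded number of steps, conjugating $\rho_v$ when necessary.

We first apply Lemma \ref{lem:tame} to the prime-to-$p$ part of $\Phi$, then Lemma \ref{lem:wild} with $K=F$ to the successive layers of its $p$-part, and then Lemma \ref{lem:tame} to $V=C$. This gives a homomorphism $\Gamma_F\to C\rtimes\Phi$ whose ramified places other than $v$ have total degree $\ll(\log e)^{O(1)}$. It is tame at $v$, so the field $K_1$ which it cuts out has genus $O(e)$.

Next, we apply Lemma \ref{lem:wild} to the layers of the lower $p$-central series of $P$. The group $P$ acts trivially on them, so their splitting fields $K$ lie in $K_1$. Theorem \ref{thm:unramified} gives $\log\#\Pic(K)[p]\le\epsilon e+O_\epsilon(1)$. Hence each step adds one place, of degree $O(\epsilon e)+O_\epsilon(1)$. The proposition follows by rescaling $\epsilon$.

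\section{Classifying stacks}\label{sec:BG}

After a choice of a uniformizer, $\Delta_G(k_v)$ is the set of Frobenius-invariant classes of $G$-torsors over $\Fnr$. Each such class comes from a torsor over $F_v$, because $\Gamma_v$ is the semidirect product of the inertia group and $\widehat{\ZZ}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $s>a_F(c)$ and $\epsilon>0$. We group the torsors $x$ according to the family $(x_v)_v$. By Theorem \ref{thm:northcott},
\[
\sum_xH_c(x)^{-s-\epsilon}\ll\prod_v\Bigl(1+\sum_{\xi\in\Delta_G(k_v)\setminus\{o\}}q_v^{-sc(\xi)}\Bigr)<\infty .
\]
So $N_c(B)\ll B^{s+\epsilon}$, and the upper limit is at most $a_F(c)$.

For the lower bounds, let $N_{\mathrm{loc}}(B)$ be the number of pairs $(v,\xi)$ with $o\ne\xi\in\Delta_G(k_v)$ and $q_v^{c(\xi)}\le B$. The locus $\{\bd\le d_0\}$ in $\Delta_G$ involves only finitely many ramification data, so it is constructible and of finite type \cite[Section 2.1]{DY25}. Hence it is covered by finitely many sectoroids, and $c$ is bounded on it. Moreover, $c(\xi)\ge\epsilon_0$ for $\xi\ne o$. Therefore, Proposition \ref{prop:global} assigns to each pair $(v,\xi)$ a torsor $x$ with $x_v=\xi$ and $H_c(x)\le C_\epsilon B^{1+\epsilon}$. A given $x$ arises from $O(\log B)$ pairs, since $v$ is one of its ramified places. Thus
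\begin{equation}\label{eq:lower}
N_c(C_\epsilon B^{1+\epsilon})\gg N_{\mathrm{loc}}(B)/\log B .
\end{equation}

By the definition of $a_F(c)$, we have $\limsup\log N_{\mathrm{loc}}(B)/\log B=a_F(c)$. By the Lang--Weil estimate, $\#A_i(k_v)\gg_i q_v^{\dim A_i}$ whenever $\deg v$ is a large multiple of a suitable integer. It follows that
\[
N_{\mathrm{loc}}(B)\gg_i B^{(\dim A_i+1)/c(A_i)}/\log B
\]
for every $i$ and all large $B$. Together with \eqref{eq:lower}, these two facts prove the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) In the tame case, $\Delta_G$ has finitely many geometric points. So $c$ is strongly positive, and \eqref{eq:local} converges for $s>1/\min_{\xi\ne o}c(\xi)=a(c)$.

(2) Let $G=S_n$ and let $c$ be the discriminant exponent of the associated algebra of degree $n$. This is a raising function by \cite[Theorem 9.8]{TY23}. It is strongly positive, since the discriminant exponent of a Galois closure is at most a constant multiple of that of the algebra. The Serre--Bhargava mass formula \cite{Bha07,Ked07} shows that the sum of $q_v^{-c(E)}/\#\operatorname{Aut}(E)$ over the ramified \'etale $F_v$-algebras $E$ of degree $n$ is $O_n(q_v^{-1})$. So, for $s>1$, the inner sum of \eqref{eq:local} is $O_n(q_v^{-s})$, and $a_F(c)\le1$. On the other hand, ramified quadratic algebras give a point with $c=1$ if $p$ is odd, and a one-dimensional family with $c=2$ if $p=2$. Hence $a(c)\ge1$, and Theorem \ref{thm:main} applies.
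\end{proof}

We can now also replace finiteness with a polynomial bound under exactly the hypotheses of \cite[Theorem 5.2]{DY25}.

\begin{cor}
Let $\cX$ be a quasi-nice stack, let $\cL$ correspond to an ample $\QQ$-line bundle on the coarse moduli space $X$, and let $c$ be strongly positive. Then
\[
\#\{x\in\cX\langle F\rangle\mid H_{\cL,c}(x)\le B\}\ll B^{O(1)}.
\]
\end{cor}

\begin{proof}
These points satisfy $H_\cL(x)\le B$ and $H_c(x)\ll B$. So they have $B^{O(1)}$ images in $X(F)$. Fix one point $x$ over each image. Any other point $x'$ over it is determined by the torsor $\Iso(x,x')$, whose discriminant is $\ll B^{O(1)}$ by Lemma \ref{lem:iso}. Each \'etale algebra of bounded degree has boundedly many torsor structures, so we conclude by Corollary \ref{cor:main}(2).
\end{proof}

\section{An example in dimension one}\label{sec:example}

For $\B G$, Theorem \ref{thm:main} shows that a strongly positive raising function always has at least $B^{a-\epsilon}$ points of height at most $B$. We now show that the conjectured lower bound can fail in dimension one, even when there are only finitely many sectoroids. We use the definitions of \cite[Section 6]{DY25}. As in \cite[Sections 9--11]{DY25}, the augmented class of a curve counts all of its points whose arcs lie in a twisted sectoroid.

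\begin{prop}
There are a sectoroid subdivision for $X=\PP^1$ with one twisted sectoroid and a compatible nef and big raised line bundle $(\cO(1),c)$ such that $a(\cO(1),c)=4p$ and $b(\cO(1),c)=1$, whereas
\[
\#\{x\in X(F)\mid H_{\cO(1),c}(x)\le B\}\ll B^{4p-2}.
\]
\end{prop}

\begin{proof}
Let $f$ be the coordinate on $X$, let $j:=1/f$ and let $m:=p(p-1)$. Let $A_1$ be the set of arcs with $\ord f=-m$ and $\ord df=p$, let $A_0$ be its complement, and let $A_\infty=\emptyset$. These sets are invariant under reparametrization. In terms of $j$, the conditions read $\ord j=m$ and $\ord dj=2m+p$. Apart from open conditions, they ask for the vanishing of the coefficients of $t^i$ for $i<m$, and for $m<i\le2m+p$ with $p\nmid i$. So $A_1$ is an irreducible stable set of codimension $2m$. We obtain a sectoroid subdivision, with augmented canonical class $\mathfrak K_X=-2[\mathrm{pt}]+(2m-1)[A_1]^*$.

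The augmented class of a curve is $d[X]+n[A_1]$ with $0\le mn\le d$. The class $m[X]+[A_1]$ occurs. Indeed, an arc in $A_1$ defines a separable extension of $\bar k((j))$ of degree $m$. By Krasner's lemma, it is the completion of an extension of $\bar k(j)$ of degree $m$. Hence the cone of moving curves is generated by $[X]$ and $m[X]+[A_1]$. Put $c(A_1):=-m+1/(4p)$. On the two generators, $-\mathfrak K_X$ takes the values $2$ and $1$, while $(\cO(1),c)$ takes the values $1$ and $1/(4p)$. So $(\cO(1),c)$ is nef and big, with $a=4p$ and $b=1$.

Now let $f\in F$ have degree $d$, and let $n$ be the total degree of the places at which its arc lies in $A_1$. Then $H_{\cO(1),c}(f)\ge q^{d-mn}$. If $n>0$, then $df\ne0$, and counting its zeros and poles gives $pn-2(d-mn)\le2g_F-2$. In all cases, we get $d\le(2p-1)(d-mn)+O(1)$. There are $O(q^{2d})$ elements of $F$ of degree at most $d$, and the bound follows.
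\end{proof}

Thus, in positive dimension, the class of raising functions allowed in \cite[Conjecture 1.1]{DY25} cannot be defined by a convergence condition alone. It must also exclude obstructions of Riemann--Hurwitz type.

\end{document}
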